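\documentclass[reqno,a4paper]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\val}{val}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cH}{\mathcal{H}}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{Finite sets of diffeomorphisms that detect the underlying manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed connected smooth manifold of dimension $n\ge3$. We construct a finite system of group equations, together with one inequation, that has a solution in $\Diff^\infty(M)$. If it has a solution in $\Diff^\infty(N)$, where $N$ is closed, connected and of dimension at most $n$, then $N$ is homeomorphic to a finite cover of $M$.
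\end{abstract}

\maketitle

\section{Introduction}

\noindent Let $M$ be a closed connected smooth manifold. We write $\Diff(M)$ for its group of $C^\infty$-diffeomorphisms and $\Diff_0(M)$ for the identity component. We ask how small a part of the multiplication table of $\Diff(M)$ is needed in order to recognize $M$.

The whole table is enough, by Filipkiewicz's smooth counterpart \cite{Fil} of a theorem of Whittaker \cite{Whi}. Answering a question of Ghys, Hurtado \cite{Hur} proved that a nontrivial homomorphism $\Diff_0(M)\to\Diff(N)$ forces $\dim N\ge\dim M$. Chen and Mann \cite{CM} described the orbits of such actions. Kim, Koberda and de la Nuez Gonz\'alez showed that the first-order theory of the homeomorphism group \cite{KKN1}, or of the diffeomorphism group \cite{KKN2}, determines the manifold. Koberda and de la Nuez Gonz\'alez \cite{KN} have a version for locally approximating groups. The sentences in these works quantify universally over the group, so they are not statements about a finite configuration of elements.

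Finitely generated subgroups were used by Kim and Koberda \cite{KK}, and by Mann and Wolff \cite{MW}, to detect regularity in dimension one. Escayola and Nyberg-Brodda \cite{EN} did the same on spheres and real projective spaces. Their proof rests on the rigidity theorem of Brown, Rodriguez Hertz and Wang \cite{BRW} for lattice actions, and they point out that nothing comparable is available on a general manifold.

We prove a rigidity theorem on every closed manifold of dimension at least three, using only finitely many relations. A \emph{local homomorphism} on a subset $S$ of a group is a map $\rho$ to another group such that $\rho(fg)=\rho(f)\rho(g)$ whenever $f,g,fg\in S$.

\begin{thm}\label{thm:main}
Let $M$ be a closed connected smooth manifold of dimension $n\ge3$. There are a finite set $S\subset\Diff_0(M)$ and an element $z\in S\setminus\{\id\}$ with the following property. Let $N$ be a closed connected smooth manifold with $\dim N\le n$, and let $\rho\colon S\to\Diff(N)$ be a local homomorphism with $\rho(z)\ne\id$. Then $\dim N=n$, and $N$ is homeomorphic to a finite cover of $M$.
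\end{thm}

The bound on $\dim N$ is necessary, as $N=M\times\mathbb S^1$ shows. Covers must also be allowed: if $\pi_1(M)$ has trivial center, then $\Diff_0(M)$ lifts to every cover of $M$.

The existence of $\rho$ is a single existential sentence without constants. Equivalently, it says that one finitely presented group has a smooth action on $N$ in which a given element acts nontrivially. In particular, Hurtado's inequality holds as soon as $\Diff_0(M)$ embeds in an ultrapower of $\Diff(N)$.

\begin{cor}\label{cor}
Let $M$ and $N$ be closed connected smooth manifolds, with $\dim M\ge3$.
\begin{enumerate}
\item If $\Diff(M)$ and $\Diff(N)$ satisfy the same existential sentences, then each of $M,N$ is homeomorphic to a finite cover of the other. If moreover $M$ has finite fundamental group, nonzero Euler characteristic or nonzero simplicial volume, then $M$ and $N$ are homeomorphic.
\item The existential theory of $\Diff(M)$ is undecidable.
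\end{enumerate}
\end{cor}

To our knowledge, it was not previously known that finite subsets of $\Diff(M)$ detect even the dimension of a general manifold. Our theorem has three limitations. It does not recover the smooth structure when $n\ge4$, it says nothing about actions of finite regularity, and we do not claim that the finitely presented group acts faithfully on $M$.

\subsection{Outline of the construction}
The main step, Theorem~\ref{thm:flow}, is a form of automatic continuity. For a suitable vector field $Z$ on $M$, finitely many relations force two elements of the flow of $Z$ to be sent to the corresponding elements of a smooth flow on $N$. To achieve this, we encode a counter machine in a few diffeomorphisms. The machine computes a string of $m$ bits that has no short, quickly decodable description. The relations imply that each bit can be read by a word of length $O(\log m)$. This word equals either the identity or a fixed small element of the flow, according to the value of the bit. On the other hand, $o(m)$ bits suffice to describe a smooth map to any precision polynomial in $m$. So the small element must act on $N$ almost as the identity, since otherwise the action would compress the string.

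Once flows are available, commutation relations produce affine charts on $N$. Further relations force the transition maps between these charts to be uniformly close to those of $M$. The charts can then be glued to a covering map.

Several ingredients have well-known sources. Storing a sequence in one diffeomorphism, so that short words recover its terms, goes back to Calegari and Freedman \cite{CF} and Militon \cite{Mil}. Hurtado \cite{Hur} used this to prove continuity, with a generating set that depends on the sequence. Kharlampovich \cite{Kha} simulated counter machines in an abelian subgroup. The bound on the information in a smooth map is that of Kolmogorov and Tikhomirov \cite{KT}. Lemma~\ref{lem:test} imitates the finite presentation of Thompson's group $F$. The gluing follows Cheeger and Kister \cite{CK}, whose work is also used in \cite{KKN1}.

\section{Preliminaries}

\noindent Fix $M$ with $n=\dim M\ge3$, and put $\G=\Diff_0(M)$. Throughout,
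\[
\lambda=\frac{1+\sqrt5}{2},\qquad \Lambda=\Z+\Z\lambda,\qquad [f,h]=fhf^{-1}h^{-1}.
\]
The ring $\Lambda$ is dense in $\R$, and $\lambda^{-1}=\lambda-1$ belongs to it. The time-$s$ map of a vector field $Z$ is written $\exp(sZ)$.

\subsection{Imposing relations}
For a finite set $S\subset\G$, let $P=P_S$ be the group with generating set $S$ and a relation $f\cdot g=h$ for each identity $fg=h$ among elements of $S$. Local homomorphisms on $S$ are the same as homomorphisms from $P$.

A relation that is true in $\G$ becomes true in $P$ once $S$ contains the identity, the letters of the relation, their inverses and its initial subwords. To \emph{impose} a relation is to enlarge $S$ in this way. A property of pairs $(N,\rho)$, with $N$ a closed manifold, \emph{can be enforced} if, for some finite $S$, it holds for every local homomorphism $\rho$ to $\Diff(N)$ whose domain contains $S$. Finitely many such properties can be enforced at once.

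We use repeatedly the following consequence of the chain rule. A word of length $\ell$ in finitely many fixed diffeomorphisms of a closed manifold has $C^r$-norm at most $C_r^{\ell+1}$, for some constant $C_r$.

\subsection{Boxes and admissible vector fields}
Identify $(-1,1)$ with $\R$ by an increasing diffeomorphism $y\mapsto x(y)$ equal to $\pm\exp\exp(1/(1-|y|))$ near $\pm1$. The fields $\partial_x$ and $x\partial_x$ are flat at $y=\pm1$, and we extend them by zero to $(-2,2)$. A function of $x$ that is constant near $\pm\infty$ is extended by those constants.

A \emph{box} is a smoothly embedded copy of $[-2,2]^n$ in $M$. Its \emph{cube} is the subset $(-1,1)^n=\R^n$, with coordinates $x_1,\dots,x_n$ and the maximum norm $|x|$. Choose compactly supported functions $\chi,\tilde\chi$ on $(-2,2)$, with $\chi=1$ on $[-1,1]$ and $\tilde\chi=1$ on the support of $\chi$. Put
\[
X_j=\Big(\prod_{k\ne j}\chi(y_k)\Big)\partial_{x_j},\qquad
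H_j=\Big(\prod_{k\ne j}\tilde\chi(y_k)\Big)x_j\partial_{x_j}.
\]
These are smooth fields on $M$ whose flows preserve the cube. They commute pairwise, except that
\begin{equation}\label{eq:scale}
\exp(sH_j)_*X_j=e^sX_j .
\end{equation}
For fixed $j$, all fields of the form $\mu(x_j)X_k$ with $k\ne j$ commute with one another, and $\exp(sH_k)$ multiplies $\mu(x_j)X_k$ by $e^s$.

A vector field $Z$ is \emph{admissible} if $g_*Z=\lambda Z$ for some $g\in\G$ such that $Z$ and $g$ are both supported in the interior of one box. The fields $X_j$, and $\mu(x_j)X_k$ for $k\ne j$, are admissible. So are scalar multiples and $\G$-conjugates of admissible fields.

\begin{lemma}\label{lem:factor}
Let $\Omega\subset M$ be open and connected. Every diffeomorphism isotopic to the identity with compact support in $\Omega$ is a product of time-one maps of admissible fields supported in $\Omega$.
\end{lemma}
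\begin{proof}
Such products form a nontrivial normal subgroup of $\Diff_c(\Omega)_0$, and this group is simple by Thurston's theorem \cite{Thu}.
\end{proof}

\subsection{Counter machines}
A \emph{machine} has finitely many states, including an initial state and two halting states $q_0,q_1$. A configuration is a pair $(q,c)$ with $q$ a state and $c\in\N^3$, where $0\in\N$. Each non-halting state $q$ has an index $j\in\{1,2,3\}$ and two moves of the form
\[
(q,c)\mapsto(q',c+\Delta),\qquad \Delta\in\{0,\pm e_j\}.
\]
The first move is used when $c_j=0$, and has $\Delta\ne-e_j$. The second is used when $c_j\ge1$. The machine \emph{outputs} $\iota\in\{0,1\}$ on input $c$ if, started at $c$ in the initial state, it reaches $(q_\iota,0)$.

\begin{lemma}\label{lem:minsky}
For every partial recursive $F\colon\N^2\to\{0,1\}$, some machine outputs $F(a,b)$ on input $(a,b,0)$ whenever $F(a,b)$ is defined.
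\end{lemma}
\begin{proof}
Using the third counter for doubling, replace $(a,b,0)$ by $(k,0,0)$, where $k=2^b(2a+1)$, and then by $(0,2^k,0)$. By Minsky's theorem \cite[Chapter 14]{Min}, two counters suffice to compute any partial recursive function of $k$ from $2^k$. Finally, empty the counters.
\end{proof}

Fix a universal Turing machine with polynomial simulation overhead. Let $\omega_m\in\{0,1\}^m$ be the lexicographically first string that is not printed, within $2^m$ steps, by any program of fewer than $m$ bits. Such a string exists because there are fewer than $2^m$ of these programs. The map $m\mapsto\omega_m$ is computable.

\subsection{Three classical facts}
\begin{enumerate}
\item[(F1)] Every positive element of $\Lambda$ is a finite sum of distinct integer powers of $\lambda$ \cite{FS}.
\item[(F2)] A continuous homomorphism $\R\to\Diff(N)$, with $N$ closed, is the flow of a smooth vector field \cite[Chapter V]{MZ}.
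\item[(F3)] Let $C\subset\Omega\subset M$, with $C$ compact and $\Omega$ open, and let $\eta>0$. Every topological embedding $\Omega\to M$ close enough to the inclusion agrees on $C$ with a homeomorphism of $M$ that is $\eta$-close to the identity \cite[Theorem 5.1]{EK}.
\end{enumerate}

\section{Constructing the relations}\label{sec:relations}

\noindent This section proves the following statement. It requires no bound on $\dim N$.

\begin{theorem}\label{thm:flow}
Let $Z$ be admissible. It can be enforced that there is a smooth vector field $\hat Z$ on $N$ with $\rho(\exp sZ)=\exp s\hat Z$ for $s\in\{1,\lambda\}$.
\end{theorem}

Let $g_*Z=\lambda Z$ as in the definition. Choose a box so that the supports of $Z$ and $g$ lie in the part $\{|x|<1/4\}$ of its cube. Write
\[
\phi^s=\exp(sZ),\qquad t_j=\exp X_j,\qquad \delta_j=\exp((\log2)H_j)\qquad(j=1,2,3).
\]
Impose $[\phi^1,\phi^\lambda]=1$, so that $\phi^s$ is defined in $P$ for all $s\in\Lambda$. Impose also
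\[
g\phi^sg^{-1}=\phi^{\lambda s}\quad(s=1,\lambda),\qquad [t_j,t_k]=1,\qquad \delta_jt_j\delta_j^{-1}=t_j^2 .
\]
The first of these then holds in $P$ for all $s\in\Lambda$. For $c\in\Z^3\subset\R^n$, put
\[
t^c=t_1^{c_1}t_2^{c_2}t_3^{c_3},\qquad \sigma(c)=c_1+c_2+c_3 .
\]
Binary expansion writes $t^c$, in $P$, as an explicit word of length $O(\log(2+|c|))$. Let
\[
A=\langle\phi^1,\phi^\lambda,g\rangle\le P,\qquad A_c=t^cAt^{-c}.
\]
In $\G$, the group $A_c$ is supported in the set $\{|x-c|<1/4\}$, which we call \emph{slot $c$}.

\subsection{Testing a counter}
The next lemma lets finitely many relations express commutation with infinitely many of the groups $A_c$.

\begin{lemma}\label{lem:test}
Let $j\in\{1,2,3\}$, and let $I$ be $\{0\}$ or $\{1,2,\dots\}$. There is a finite set $T\subset\G$ whose elements are the identity on every slot $c$ with $c_j\notin I$, and such that, after finitely many relations are imposed, $\langle T\rangle\le P$ contains $A_c$ whenever $c_j\in I$.
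\end{lemma}
\begin{proof}
Below, $k$ ranges over $\{1,2,3\}\setminus\{j\}$, and $u_k=\exp(\mu(x_j)X_k)$ for a cut-off function $\mu$. The $t_k$ and $u_k$ all commute, and we impose this. Hence, if every $t_k^{-1}u_k$ centralizes a subgroup $B\le P$, then
\begin{equation}\label{eq:tu}
t^cBt^{-c}=u^cBu^{-c}\quad\text{whenever }c_j=0,\qquad\text{where }u^c=\textstyle\prod_k u_k^{c_k}.
\end{equation}

Suppose first that $I=\{0\}$. Take $\mu$ supported in $(-1/2,1/2)$ and equal to $1$ on $[-1/4,1/4]$. Then $t_k^{-1}u_k$ commutes with the generators of $A$, and we impose this. By \eqref{eq:tu}, the $u_k$ and the generators of $A$ form a suitable set $T$.

Now let $I=\{1,2,\dots\}$, and write $A_m=A_{me_j}$. Choose functions $\mu,\nu,\theta$ with values in $[0,1]$ as follows:
\begin{itemize}
\item $\mu=0$ on $(-\infty,1/2]$ and $\mu=1$ on $[5/8,\infty)$;
\item $\nu=0$ on $(-\infty,5/8]$ and $\nu=1$ on $[3/4,\infty)$;
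\item $\theta$ depends on the coordinates other than $x_j$, has compact support in $\R^{n-1}$, and equals $1$ on $[-1/4,1/4]^{n-1}$.
\end{itemize}
Put
\[
t'=\exp(\theta X_j),\qquad u=\exp(\nu(x_j)\theta X_j),\qquad u'=t_jut_j^{-1},\qquad f=t'^{-1}u .
\]
The element $t_j^{-1}t'$ commutes with $t_j$ and with $A$. Once this is imposed, $t'A_mt'^{-1}=A_{m+1}$ in $P$ for all $m$. The element $f$ is the identity on $\{x_j\ge3/4\}$. So it commutes with $A_1$, $A_2$ and $u'$, and we impose this too.

We claim that $f$ centralizes $A_m$ in $P$ for every $m\ge1$. Let $m\ge3$, and assume this for $1\le i<m$. For these $i$ we have $uA_iu^{-1}=A_{i+1}$. Conjugating by $t_j$ gives $u'A_{i+1}u'^{-1}=A_{i+2}$. Thus $A_m=u'^{\,m-2}A_2u'^{\,2-m}$, which commutes with $f$. This proves the claim. It follows that $A_m\subset\langle A_1,u\rangle$ for all $m\ge1$.

Finally, $t_k^{-1}u_k$ is the identity on $\{x_j\ge5/8\}$, so we may impose that it commutes with $A_1$ and $u$. Apply \eqref{eq:tu} with $B=A_m$. It shows that $u$, the $u_k$ and the generators of $A_1$ form a suitable set $T$.
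\end{proof}

\subsection{Simulating a machine}

\begin{proposition}\label{prop:machine}
Fix a machine. There is $E\in\G$ such that the following holds after finitely many relations are imposed. If the machine outputs $\iota$ on input $c$, then in $P$
\[
w_c:=[g,\,t^{-c}Et^c]=\phi^{\,\iota\lambda^{-\sigma(c)-1}}.
\]
\end{proposition}
\begin{proof}
Put $\val(q,c)=1$ if $c\in\N^3$ and the run from $(q,c)$ reaches $(q_1,0)$. Put $\val(q,c)=0$ for all other $c\in\Z^3$. Define
\[
W_q=\sum_{c\in\N^3}\val(q,c)\,\lambda^{-\sigma(c)}\,(t^c)_*Z,\qquad E_q^s=\exp(sW_q).
\]
The word length of $t^c$ is logarithmic, so each $C^r$-norm of $(t^c)_*Z$ grows at most polynomially in $\sigma(c)$. Hence the series converges to a smooth field, which vanishes outside the slots. Note that $W_{q_1}=Z$ and $W_{q_0}=0$. Impose $[E_q^1,E_q^\lambda]=1$ for each $q$, so that $E_q^s$ is defined in $P$ for $s\in\Lambda$.

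Consider a move $(q,c)\mapsto(q',c+\Delta)$, used when $c_j\in I$. For $s\in\{1,\lambda\}$, the element
\[
R=E_q^{-s}\cdot t^{-\Delta}E_{q'}^{s\lambda^{\sigma(\Delta)}}t^{\Delta}
\]
is, in $\G$, the time-$s$ map of the field
\[
\sum_{c\in\Z^3}\big(\val(q',c+\Delta)-\val(q,c)\big)\lambda^{-\sigma(c)}(t^c)_*Z .
\]
The coefficient vanishes when $c_j\in I$. Therefore $R$ commutes with the set $T$ of Lemma~\ref{lem:test}. We impose these relations for every move. Then $R$ centralizes $A_c$ in $P$ whenever $c_j\in I$.

Suppose that the run from $(q,c)$ reaches $(q_\iota,0)$. We claim that, for all $s\in\Lambda$, the elements
\[
t^{-c}E_q^st^c\qquad\text{and}\qquad\phi^{\,\iota s\lambda^{-\sigma(c)}}
\]
of $P$ induce the same conjugation on $A$. We use induction on the length of the run, the case of length zero being clear. The values of $s$ for which the claim holds form a subgroup, so we may take $s\in\{1,\lambda\}$. Let $R$ correspond to the first move. Since $R$ centralizes $A_c$, the element $t^{-c}E_q^st^c$ acts on $A$ in the same way as
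\[
t^{-c}E_q^sR\,t^c=t^{-(c+\Delta)}E_{q'}^{s\lambda^{\sigma(\Delta)}}t^{c+\Delta}.
\]
The inductive hypothesis now gives the claim.

Take $E=E_q^1$, where $q$ is the initial state. With $s=\iota\lambda^{-\sigma(c)}$ we obtain $w_c=[g,\phi^s]=\phi^{(\lambda-1)s}=\phi^{s/\lambda}$.
\end{proof}

\subsection{Forcing a flow}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
By Lemma~\ref{lem:minsky}, there is a machine that outputs the $i$-th bit of $\omega_m$ on input $(m-i,i,0)$, for $1\le i\le m$. Impose the relations of Proposition~\ref{prop:machine} for this machine. Let $\rho\colon P\to\Diff(N)$ be a homomorphism, and put
\[
\alpha_m=\rho(\phi^{\lambda^{-m-1}}).
\]
We have explicit words $w_{m,1},\dots,w_{m,m}$, of length at most $C\log m$ for $m\ge2$, such that $\rho(w_{m,i})$ is $\alpha_m$ if the $i$-th bit of $\omega_m$ is $1$, and is the identity otherwise.

Embed $N$ in some $\R^d$. Extend the images of the generators and of their inverses to smooth compactly supported maps $\R^d\to\R^d$, with a common Lipschitz constant $L\ge2$. We claim that, for every integer $k\ge1$,
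\begin{equation}\label{eq:small}
\|\alpha_m-\id\|_{C^0}<m^{-k}\qquad\text{for all large }m .
\end{equation}

Suppose instead that $|\alpha_m(p)-p|\ge m^{-k}$ for some $p\in N$. If $p$ and the extended maps are known up to an error $m^{-k'}$, then each $\rho(w_{m,i})(p)$ can be computed up to an error $O(L^{C\log m}m^{-k'})$. Choose $k'$, independently of $m$, so that this is $o(m^{-k})$. For large $m$, comparing the result with $p$ then reveals the $i$-th bit of $\omega_m$.

To specify the extended maps to this precision, take a grid of mesh comparable to $m^{-1/(2d)}$ on a large cube containing their supports. At each grid point, record the Taylor polynomials of degree $2dk'$, with coefficients rounded to $O(\log m)$ bits. There are $O(\sqrt m)$ grid points. So the maps, the point $p$ and the number $m$ are specified by $O(\sqrt m\log m)$ bits. From these data a fixed algorithm prints $\omega_m$ in time polynomial in $m$. For large $m$ this contradicts the definition of $\omega_m$, and \eqref{eq:small} follows.

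For large $m$, the string $\omega_m$ is not $00\dots0$, so $\alpha_m=\rho(w_{m,i})$ for some $i$. Thus every $C^r$-norm of $\alpha_m$ is bounded by a polynomial in $m$. Combining \eqref{eq:small} with the interpolation inequality $\|f\|_{C^r}^2\le C_r\|f\|_{C^0}\|f\|_{C^{2r}}$, we get
\[
\sum_m\|\alpha_m-\id\|_{C^r}<\infty\qquad\text{for every }r .
\]
If $\|h-\id\|_{C^r}\le1$, then $\|\alpha_mh-h\|_{C^r}\le C_r'\|\alpha_m-\id\|_{C^r}$. Hence finite products of distinct $\alpha_m$ with $m\ge m_0$ tend to the identity in $\Diff(N)$, uniformly as $m_0\to\infty$. By (F1), the homomorphism $s\mapsto\rho(\phi^s)$ is continuous on $\Lambda$. Since $\Diff(N)$ is a Polish group, it extends continuously to $\R$. Now apply (F2).
\end{proof}

The field $\hat Z$ is unique, because the times $1$ and $\lambda$ generate a dense subgroup of $\R$. For the same reason, each of the following implications can be enforced by imposing finitely many relations among time-$1$ and time-$\lambda$ maps. Here $Z,Z',Z''$ are given admissible fields and $h\in\G$.
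\begin{enumerate}
\item[(T1)] If $[Z,Z']=0$, then $[\hat Z,\hat Z']=0$. If also $Z''=Z+Z'$, then $\hat Z''=\hat Z+\hat Z'$.
\item[(T2)] If $h_*Z=Z'$, then $\rho(h)_*\hat Z=\hat Z'$. If $h_*Z=\lambda Z$, then $\rho(h)_*\hat Z=\lambda\hat Z$.
\end{enumerate}

\section{Proof of Theorem \ref{thm:main}}

\noindent Fix a box, and put
\[
H=(\log\lambda)\sum_jH_j,\qquad D=\exp H,\qquad z=\exp X_1 .
\]
Then $D(x)=\lambda x$ on the cube, and $D_*X_j=\lambda X_j$. From now on we consider only pairs $(N,\rho)$ with $N$ connected, $\dim N\le n$ and $\rho(z)\ne\id$. We apply Theorem~\ref{thm:flow}, (T1) and (T2) to the finitely many admissible fields that occur below. We also impose all the finitely many product formulas that we use.

By Lemma~\ref{lem:factor}, $D$ is a product of time-one maps of admissible fields supported in the box. Let $\X$ consist of these fields together with $X_1,\dots,X_n$. Thus $\rho(D)$ is a product of time-one maps of fields in $\hat\X$, and $\rho(D)_*\hat X_j=\lambda\hat X_j$. For $v\in\R^n$, put
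\[
\tau_v=\exp\Big(\sum_jv_jX_j\Big),\qquad\hat\tau_v=\exp\Big(\sum_jv_j\hat X_j\Big).
\]
Let $U\subset N$ be the open set on which the commuting fields $\hat X_1,\dots,\hat X_n$ are linearly independent. Its components are the open orbits of the action $v\mapsto\hat\tau_v$. We call them \emph{sheets}.

For $\kappa\in\G$, the \emph{box} and the \emph{cube of $\kappa$} are the images under $\kappa$ of the fixed box and cube. We write $U_\kappa=\rho(\kappa)U$.

The last step of the proof uses the following proposition, which is proved in Section~\ref{sec:glue}. Here $d$ is a Riemannian distance on $M$.

\begin{proposition}\label{prop:glue}
Let $K_i\subset C_i\subset M$, for $1\le i\le l$, where $C_i$ is an open ball, $K_i$ is compact, and the interiors of the $K_i$ cover $M$. There is $\varepsilon>0$ with the following property. Let $N$ be a closed connected $n$-manifold, let $N_i\subset N$ be nonempty open sets, and let $F_i\colon N_i\to C_i$ be finite coverings. Assume that, for all $i,j$ and all $p\in F_i^{-1}(K_i)$:
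\begin{enumerate}
\item[(a)] if $F_i(p)\in K_j$, then $p\in N_j$ and $d(F_i(p),F_j(p))<\varepsilon$;
\item[(b)] if $p\in F_j^{-1}(K_j)$, then $d(F_i(p),F_j(p))<\varepsilon$.
\end{enumerate}
Then there is a finite topological covering map $N\to M$.
\end{proposition}

\subsection{Disjointness and inclusion}

\begin{lemma}\label{lem:disjoint}
Let $h,h'\in\Diff(N)$. If every field of $h_*\hat\X$ commutes with every field of $h'_*\hat\X$, then $hU\cap h'U=\emptyset$.
\end{lemma}
\begin{proof}
On $h'U$, the fields $h'_*\hat X_j$ form a commuting frame. A field that commutes with this frame has constant coefficients on each component of $h'U$, and its flow preserves each component. So the fields of $h_*\hat\X$ commute with one another on $h'U$. It follows that $h\rho(D)h^{-1}$ preserves $h'U$ and leaves $h_*\hat X_1$ invariant there. It also multiplies this field by $\lambda$. Hence $h_*\hat X_1=0$ on $h'U$.
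\end{proof}

\begin{lemma}\label{lem:include}
Suppose that the box of $\kappa$ lies in the fixed cube. Let $\cZ\supset\kappa_*\X$ be a finite set of admissible fields with compact support in that cube. Let $\cH\le\Diff(N)$ be generated by the flows of the fields in $\hat\cZ$. It can be enforced that
\begin{enumerate}
\item $hU_\kappa\subset U$ for every $h\in\cH$;
\item $U\ne\emptyset$, and therefore $\dim N=n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $a\in\N$ so that all fields of $\cZ$ are supported in $\{|x|<a/3\}$. Let $\mu$ be supported in $(-2a/3,2a/3)$ and equal to $1$ on $[-a/3,a/3]$. Fix $j$, and for $k\ne j$ write
\[
X_k=Y_k+Y_k',\qquad Y_k=\mu(x_j)X_k,\qquad Y_k'=(1-\mu(x_j))X_k .
\]
The fields $Y_k,Y'_k$ are admissible and all commute. The $Y_k'$ commute with $\cZ$. For $1\le i\le n+n^2$, both $\cZ$ and the $Y_k$ commute with $(\tau_{iae_j})_*\cZ$. Enforce the corresponding statements on $N$, for every $j$.

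Let $w\in\R^n$ with $w_j=0$, and let $Z\in\cZ$. Then
\[
(\hat\tau_{-w})_*\hat Z=\exp\Big(-\sum_{k\ne j}w_k\hat Y_k\Big)_*\hat Z,
\]
and this field commutes with $(\hat\tau_{iae_j})_*\hat\cZ$. Pushing forward by $\hat\tau_w$, we find
\begin{equation}\label{eq:comm}
[\hat Z,(\hat\tau_v^{\,i})_*\hat Z']=0\qquad(Z,Z'\in\cZ,\ 1\le i\le n+n^2)
\end{equation}
for every $v\in\R^n$ that has some coordinate equal to $a$.

Let $p\notin U$. Some nonzero linear combination $\sum v_j\hat X_j$ vanishes at $p$. After rescaling, some coordinate of $v$ equals $a$. Then $\hat\tau_v$ fixes $p$, and \eqref{eq:comm} holds.

To prove (1), let $h\in\cH$. By \eqref{eq:comm}, the groups $\cH$ and $\hat\tau_v\cH\hat\tau_v^{-1}$ commute. Lemma~\ref{lem:disjoint} gives $hU_\kappa\cap\hat\tau_vhU_\kappa=\emptyset$. Since $\hat\tau_v$ fixes $p$, it follows that $p\notin hU_\kappa$.

To prove (2), note that $(\hat\tau_v)_*$ acts invertibly on the space of $1$-jets of vector fields at $p$, which has dimension at most $n+n^2$. By the Cayley--Hamilton theorem, the $1$-jet of $\hat Z'$ is a linear combination of those of the fields $(\hat\tau_v^{\,i})_*\hat Z'$ with $1\le i\le n+n^2$. So \eqref{eq:comm} gives $[\hat Z,\hat Z'](p)=0$. If $U$ were empty, all fields of $\hat\cZ$ would commute, and hence so would all fields of $\hat\X$. Then $\rho(D)$ would preserve $\hat X_1$. This would force $\hat X_1=0$, contrary to $\rho(z)\ne\id$.
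\end{proof}

For given $\kappa,\kappa'\in\G$, these two lemmas, the second applied to $\kappa'^{-1}\kappa$, allow us to enforce the following.
\begin{enumerate}
\item[(D)] If the boxes of $\kappa$ and $\kappa'$ are disjoint, then $U_\kappa\cap U_{\kappa'}=\emptyset$.
\item[(I)] If the box of $\kappa$ lies in the cube of $\kappa'$, then $U_\kappa\subset U_{\kappa'}$.
\end{enumerate}

\subsection{Affine charts on $N$}
Fix $b\in\G$ whose box lies in $\{|x|<2\}$ and whose cube contains $\{|x|\le1\}$. By Lemma~\ref{lem:include}, we enforce $\emptyset\ne U_b\subset U$. Call a sheet \emph{good} if it meets $U_b$. Put $Q=\{|x|\le1/2\}$.

\begin{proposition}\label{prop:sheets}
It can be enforced that there are finitely many good sheets, and that each good sheet $O$ has coordinates $O\cong\R^n$ in which
\[
\hat\tau_v(x)=x+v,\qquad\rho(D)(x)=\lambda x,\qquad Q\subset\overline{U_b\cap O}\subset10Q .
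\]
\end{proposition}
\begin{proof}
We first show that $\rho(D)$ preserves each good sheet. Let $H'$ be a field with compact support in the cube that equals $H$ on $\{|x|\le4\}$. Put $D'=\exp H'$ and $e=D'^{-1}D$. For $0\le s\le1$, the map $\exp(-sH')\exp(sH)$ is the identity on $\{|x|\le2\}$. By Lemma~\ref{lem:factor}, $e$ is therefore a product of time-one maps of admissible fields supported away from the box of $b$. These fields commute with $b_*\X$. So the corresponding flows on $N$, and hence $\rho(e)$, preserve each component $V$ of $U_b$.

Likewise, $D'$ is a product of time-one maps of admissible fields supported in the cube. Apply Lemma~\ref{lem:include} with $\kappa=b$, including these fields in $\cZ$. A path in $\cH$ joins the identity to $\rho(D')$, and it keeps $V$ inside $U$. Thus $\rho(D)V=\rho(D')V$ lies in the same sheet as $V$. So $\rho(D)O=O$ for each good sheet $O$.

The points of $O$ have a common discrete stabilizer in $\R^n$. It is invariant under multiplication by $\lambda^{\pm1}$, so it is trivial. Hence $O$ is an affine space, on which $\rho(D)$ acts with linear part $\lambda\cdot\id$. Take the fixed point of $\rho(D)$ as the origin. The fixed points of $\rho(D)$ with derivative $\lambda\cdot\id$ form a closed discrete subset of $N$. So there are finitely many good sheets.

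It remains to locate $B=U_b\cap O$. Put $\vartheta=\lambda^{-5}<1/10$. Choose a finite set $\mathcal E\subset\Lambda^n\cap Q$, containing $0$, such that the sets $w+\vartheta Q$ with $w\in\mathcal E$ cover $Q$. The box of $\tau_wD^{-5}b$ lies in $\{|x|<1\}$, hence in the cube of $b$. By (I), we can enforce
\[
w+\vartheta B\subset B\qquad(w\in\mathcal E).
\]
Every point of $Q$ has the form $w_0+\vartheta w_1+\vartheta^2w_2+\cdots$ with $w_i\in\mathcal E$. Since $B\ne\emptyset$, it follows that $Q\subset\overline B$.

Cover the shell $\{5\le|x|\le5/\vartheta\}$ by finitely many sets $v+Q$, with $v\in\Lambda^n$ and $|v|>4$. The boxes of $b$ and $\tau_vb$ are disjoint, so by (D) we can enforce $B\cap(v+B)=\emptyset$. As $B$ is open, it misses $v+\overline B\supset v+Q$. Thus $B$ misses the shell. Since $\vartheta B\subset B$, we conclude that $B\subset\{|x|<5\}$.
\end{proof}

\subsection{Comparing the charts}
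Let $N_0$ be the union of the good sheets. Their coordinates define a finite covering $F_0$ from $N_0$ to the cube. Choose $\kappa_1,\dots,\kappa_l\in\G$ whose cubes $C_i$ cover $M$, and compact sets $K_i\subset C_i$ whose interiors cover $M$. Let $\varepsilon$ be given by Proposition~\ref{prop:glue}. Define
\[
N_i=\rho(\kappa_i)N_0,\qquad F_i=\kappa_i\circ F_0\circ\rho(\kappa_i)^{-1}\colon N_i\to C_i .
\]
An \emph{$i$-cell} is an element $\gamma=\kappa_i\tau_vD^{-k}$ with $v\in\Lambda^n$ and $k\in\N$. Each point of $C_i$ lies in $\gamma(\operatorname{int}Q)$ for $i$-cells $\gamma$ with $\gamma(10Q)$ arbitrarily small. The box of $\gamma b$ lies in $\gamma(4Q)$, and its cube contains $\gamma(Q)$. For any given $i$-cell, Proposition~\ref{prop:sheets} allows us to enforce
\begin{equation}\label{eq:cell}
F_i^{-1}(\gamma(Q))\subset\overline{U_{\gamma b}}\subset F_i^{-1}(\gamma(10Q)).
\end{equation}
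The closure here may be taken in $N$, because the right-hand side is compact.

We enforce condition (a). Let $x\in K_i\cap K_j$. Choose a $j$-cell $\gamma'$ such that $x\in\gamma'(\operatorname{int}Q)$ and $\gamma'(10Q)$ has diameter less than $\varepsilon$. Then choose an $i$-cell $\gamma$ with $x\in\gamma(\operatorname{int}Q)$ and $\gamma(4Q)\subset\gamma'(Q)$. By (I) and \eqref{eq:cell},
\[
F_i^{-1}(\gamma(Q))\subset\overline{U_{\gamma b}}\subset\overline{U_{\gamma'b}}\subset F_j^{-1}(\gamma'(10Q)).
\]
This gives (a) whenever $F_i(p)\in\gamma(Q)$. Finitely many such sets $\gamma(Q)$ cover $K_i\cap K_j$.

We enforce condition (b). Let $(x,x')\in K_i\times K_j$ with $d(x,x')\ge\varepsilon$. Choose an $i$-cell $\gamma$ and a $j$-cell $\gamma'$ with
\[
x\in\gamma(\operatorname{int}Q),\qquad x'\in\gamma'(\operatorname{int}Q),\qquad\gamma(4Q)\cap\gamma'(4Q)=\emptyset .
\]
By (D), the open sets $U_{\gamma b}$ and $U_{\gamma'b}$ are disjoint, so the interiors of their closures are disjoint. By \eqref{eq:cell}, so are $F_i^{-1}(\gamma(\operatorname{int}Q))$ and $F_j^{-1}(\gamma'(\operatorname{int}Q))$. The set of such pairs $(x,x')$ is compact, so finitely many choices give (b).

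We have enlarged $S$ finitely many times, and never in a way that depends on $N$ or $\rho$. Proposition~\ref{prop:glue} now completes the proof of Theorem~\ref{thm:main}. \qed

\subsection{Proof of Corollary \ref{cor}}
For (1), apply Theorem~\ref{thm:main} to $M$ to obtain $\dim N\ge\dim M\ge3$. Applying it to $N$ gives the reverse inequality. The theorem then provides finite coverings $N\to M$ and $M\to N$. Under any of the additional hypotheses, the composite covering $M\to M$ has one sheet.

For (2), take disjoint recursively enumerable sets $B_0,B_1\subset\N$ that no recursive set separates. By Lemma~\ref{lem:minsky}, some machine outputs $\iota$ on input $(k,0,0)$ whenever $k\in B_\iota$. Apply Proposition~\ref{prop:machine} to this machine, with $Z\ne0$. Consider the existential sentence asserting that some homomorphism from $P$ does not kill $w_{(k,0,0)}$. It is false in every group if $k\in B_0$, and true in $\Diff(M)$ if $k\in B_1$. A decision procedure would therefore separate $B_0$ from $B_1$. \qed

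\section{Proof of Proposition \ref{prop:glue}}\label{sec:glue}

\noindent We write $V\Subset V'$ when $\overline V\subset V'$. We begin with an elementary lemma.

\begin{lemma}\label{lem:inj}
Let $\Omega'\Subset\Omega$ be open subsets of $M$. Every local homeomorphism $h\colon\Omega\to M$ that is uniformly close enough to the inclusion is injective on $\Omega'$.
\end{lemma}
\begin{proof}
Suppose that $h(x)=h(x')$ with $x,x'\in\Omega'$. Then $x'$ is close to $x$, so it lies in a coordinate ball $B\Subset\Omega$ of fixed radius centered at $x$. The degree of $h|_B$ over $h(x)$ is $1$. The local degree of $h$ is $\pm1$ and is constant on $B$. Hence $h(x)$ has exactly one preimage in $B$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:glue}]
The set $\bigcup_iF_i^{-1}(K_i)$ is compact and nonempty. We show that it is open. For small $\varepsilon$, every $\varepsilon$-ball of $M$ lies in the interior of some $K_j$. By (a), every point of the set then lies in some $F_j^{-1}(\operatorname{int}K_j)$. Since $N$ is connected, the set is all of $N$.

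For each $p\in N$, choose $i$ with $p\in F_i^{-1}(K_i)$, and put $f(p)=F_i(p)$. The function $f$ need not be continuous. By (a) and (b),
\begin{equation}\label{eq:f}
p\in f^{-1}(K_j)\cup F_j^{-1}(K_j)\quad\Longrightarrow\quad p\in N_j\ \text{ and }\ d(f(p),F_j(p))<\varepsilon .
\end{equation}

We prove the following statement by induction on $i$.

\smallskip
\noindent$(*_i)$ \emph{Let $V\Subset\bigcup_{j\le i}\operatorname{int}K_j$ be open, and let $\eta>0$. If $\varepsilon$ is small enough, independently of $N$, there is a local homeomorphism $G$ from an open set containing $f^{-1}(V)$ to $M$, with $d(G,f)<\eta$ on its domain.}
\smallskip

For $i=0$ there is nothing to prove. For the inductive step, choose open sets
\[
A_0\Subset A_1\Subset A_2\Subset A_3\Subset A_4\Subset\bigcup_{j<i}\operatorname{int}K_j,\qquad
B_0\Subset B_1\Subset B_2\Subset B_3\Subset\operatorname{int}K_i,
\]
with $V\subset A_0\cup B_0$. Let $G$ be given by $(*_{i-1})$ for the set $A_4$ and a small number $\eta'$.

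Each component $O$ of $N_i$ is mapped homeomorphically onto $C_i$ by $F_i$. By \eqref{eq:f}, for small $\varepsilon$ the local homeomorphism $G\circ(F_i|_O)^{-1}$ is defined on $A_3\cap B_3$, where it is $(\eta'+\varepsilon)$-close to the inclusion. Apply Lemma~\ref{lem:inj} and (F3). If $\eta'$ and $\varepsilon$ are small enough, this map agrees on $\overline{A_2}\cap\overline{B_2}$ with a homeomorphism $h_O$ of $M$ that is $\eta/2$-close to the identity. Define
\[
G'=G\ \text{ on }G^{-1}(A_1),\qquad G'=h_O\circ F_i\ \text{ on }O\cap F_i^{-1}(B_1).
\]
If $p$ lies in both domains, then $F_i(p)\in B_1$ is within $\eta'+\varepsilon$ of $G(p)\in A_1$. So $F_i(p)\in A_2\cap B_2$, and the two definitions agree. Thus $G'$ is a local homeomorphism. By \eqref{eq:f}, its domain contains $f^{-1}(A_0\cup B_0)$ and it is $\eta$-close to $f$, provided $\eta'$ and $\varepsilon$ are small. None of these smallness conditions involves $N$. This proves $(*_i)$.

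Taking $i=l$ and $V=M$, we obtain a local homeomorphism $N\to M$. Since $N$ is compact and $M$ is connected, it is a finite covering.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BRW} A.~Brown, F.~Rodriguez Hertz and Z.~Wang, \emph{Boundary actions by higher-rank lattices: classification and embedding in low dimensions, local rigidity, smooth factors, and $C^0$-rigidity}, preprint, 2024.
\bibitem{CF} D.~Calegari and M.~Freedman, \emph{Distortion in transformation groups}, Geom. Topol. 10 (2006).
\bibitem{CK} J.~Cheeger and J.~Kister, \emph{Counting topological manifolds}, Topology 9 (1970).
\bibitem{CM} L.~Chen and K.~Mann, \emph{Structure theorems for actions of homeomorphism groups}, Duke Math. J. 172 (2023).
\bibitem{EK} R.~Edwards and R.~Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. 93 (1971).
\bibitem{EN} M.~Escayola and C.-F.~Nyberg-Brodda, \emph{Finitely generated groups of diffeomorphisms with prescribed critical regularity in every dimension}, arXiv:2609.12919.
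\bibitem{Fil} R.~Filipkiewicz, \emph{Isomorphisms between diffeomorphism groups}, Ergodic Theory Dynam. Systems 2 (1982).
\bibitem{FS} C.~Frougny and B.~Solomyak, \emph{Finite beta-expansions}, Ergodic Theory Dynam. Systems 12 (1992).
\bibitem{Hur} S.~Hurtado, \emph{Continuity of discrete homomorphisms of diffeomorphism groups}, Geom. Topol. 19 (2015).
\bibitem{Kha} O.~Kharlampovich, \emph{A finitely presented solvable group with unsolvable word problem}, Izv. Akad. Nauk SSSR Ser. Mat. 45 (1981).
\bibitem{KK} S.-h.~Kim and T.~Koberda, \emph{Diffeomorphism groups of critical regularity}, Invent. Math. 221 (2020).
\bibitem{KKN1} S.-h.~Kim, T.~Koberda and J.~de la Nuez Gonz\'alez, \emph{First order rigidity of homeomorphism groups of manifolds}, arXiv:2302.01481.
\bibitem{KKN2} S.-h.~Kim, T.~Koberda and J.~de la Nuez Gonz\'alez, \emph{Elementary equivalence and diffeomorphism groups of smooth manifolds}, arXiv:2507.07427.
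\bibitem{KN} T.~Koberda and J.~de la Nuez Gonz\'alez, \emph{Locally approximating groups of homeomorphisms of manifolds}, arXiv:2410.16108.
\bibitem{KT} A.~Kolmogorov and V.~Tikhomirov, \emph{$\varepsilon$-entropy and $\varepsilon$-capacity of sets in function spaces}, Uspekhi Mat. Nauk 14 (1959).
\bibitem{MW} K.~Mann and M.~Wolff, \emph{Reconstructing maps out of groups}, Ann. Sci. \'Ec. Norm. Sup\'er.
\bibitem{Mil} E.~Militon, \emph{\'El\'ements de distorsion de $\mathrm{Diff}_0^\infty(M)$}, Bull. Soc. Math. France 141 (2013).
\bibitem{Min} M.~Minsky, \emph{Computation: Finite and Infinite Machines}, Prentice-Hall, 1967.
\bibitem{MZ} D.~Montgomery and L.~Zippin, \emph{Topological Transformation Groups}, Interscience, 1955.
\bibitem{Thu} W.~Thurston, \emph{Foliations and groups of diffeomorphisms}, Bull. Amer. Math. Soc. 80 (1974).
\bibitem{Whi} J.~Whittaker, \emph{On isomorphic groups and homeomorphic spaces}, Ann. of Math. 78 (1963).
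\end{thebibliography}

\end{document}
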